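\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\E}{\mathbb{E}\,}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\big\langle #1\big\rangle}

\begin{document}

\title{\Large\bf Products of Brauer $R$-matrices and the log-squared law
for intersecting loops}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $0\leqslant\om<2$ a product of $R$-matrices in the Brauer algebra
$\mathcal B_n(\om)$ defines a random diagram, known as the Brauer loop model.
The model was predicted to be in a Goldstone phase, where the number of strands
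of size $r$ grows as $\log r$. We prove an integrated form of this prediction for
all $0\leqslant\om<2$: with high probability, the number of strands leaving
a boundary segment of length $\ell$ in the half-plane lies between two constant
multiples of $(\log\ell)^2$. In the $L\times L$ square, the number of strands joining
two adjacent sides is of order $(\log L)^2$, and the product of the two spanning
numbers has mean $O((\log L)^2)$. The proofs rely on an exact identity between
the turning angles of the strands and their crossings.
\end{abstract}

\section{Introduction}

The solution of the Yang--Baxter equation with orthogonal symmetry discovered
in \cite{zz} can be written in terms of the Brauer algebra $\mathcal B_n(\om)$ as
\begin{equation}\label{rho}
\rho_{ij}(u)=1-\frac{s_{ij}}{u}+\frac{\epsilon_{ij}}{u-\varkappa},
\qquad \varkappa=\frac{\om}{2}-1,
\end{equation}
where $s_{ij}$ and $\epsilon_{ij}$ are the transposition and contraction diagrams.
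Isaev, Molev and Ogievetsky \cite{imo} obtained all primitive idempotents of
$\mathcal B_n(\om)$ from products of such factors by specializing the variables to
the contents of updown tableaux. One of the two halves of their fusion function is the
ordered product
\begin{equation}\label{prod}
\prod_{1\leqslant i<j\leqslant n}\rho_{ij}(u_i-u_j).
\end{equation}
We study products of this kind in the range of parameters relevant to statistical
mechanics. Throughout the paper $0\leqslant\om<2$ and $\ga=-\varkappa\in(0,1]$.
For $0<t<1$ we have
\begin{equation}\label{pos}
\ga\, t(1-t)\,\rho_{ij}(\varkappa t)=\ga\, t(1-t)+(1-t)\,s_{ij}+t\,\epsilon_{ij}.
\end{equation}
A product of these elements has nonnegative coefficients, so it
defines a probability measure on Brauer diagrams. The problem is to describe
a typical diagram for large $n$.

This is the intersecting loop model of Martins, Nienhuis and Rietman \cite{mnr},
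also called the {\it Brauer loop model}. Jacobsen, Read and Saleur \cite{jrs} argued
that it is governed by the Goldstone phase of the ${\rm O}(\om)$ sigma model.
The stiffness at scale $r$, which measures the number of strands spanning a region of
that size, should then grow as
\begin{equation}\label{pred}
K(r)\sim\frac{2-\om}{2\pi}\,\log r;
\end{equation}
see Nahum, Serna, Somoza and Ortu\~no \cite{nsso} and also \cite{gjs}.
Summing over scales, one expects the number $d(I)$ of strands leaving a boundary
segment $I$ of length $\ell$ to be of order $(\log\ell)^2$. A scale invariant
loop model would give $\log\ell$ instead.

These predictions come from perturbation theory, Bethe ansatz computations and
simulations. For $\om=1$ the vertices are independent and one gets a Lorentz
mirror model. Its state on a cylinder was described algebraically in
\cite{dgn,dfz,kz}, and a polynomial lower bound for the escape probability
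was given in \cite{ks}. A hierarchical version is analysed in \cite{lt}, and the
model with loop weight $2$ in \cite{r}. We have not found a proof of the Goldstone
logarithms for the planar model in the literature.

Our main result establishes the predicted order for the whole range
$0\leqslant\om<2$. In the half-plane,
\begin{equation}\label{main}
c\,(\log\ell)^2\leqslant d(I)\leqslant C\,(\log\ell)^2
\end{equation}
with probability at least $1-C\ell^{-c}$. In particular, no strand from the boundary
escapes to infinity (Corollary~\ref{cor:half}). Both inequalities are deduced from
estimates valid on an arbitrary finite arrangement of lines, uniformly in the spectral
parameters (Theorems~\ref{thm:up} and \ref{thm:low}).
For the $L\times L$ square we show that two adjacent sides are joined by order
$(\log L)^2$ strands, and that the smaller of the two spanning numbers is
$O(\log L)$ in probability (Corollary~\ref{cor:sq}). We do not obtain the
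constant in \eqref{pred}; see Remark~\ref{rem:open}.

The only property of the weights that we use is the identity of
Theorem~\ref{thm:id}. It is a diagram counterpart of the Yangian symmetry of
\eqref{rho}, which goes back to the nonlocal charge of L\"uscher \cite{l} and the
lattice currents of Bernard and Felder \cite{bf}. For loops without crossings,
such currents were identified with parafermionic observables in \cite{iwwz}.
The idea of summing a local winding relation to get a boundary identity is familiar
from \cite{ds}. In our case the identity has a term quadratic in the strands,
and we choose test functions for which this term has a definite sign.

\section{Crossing identity}

Take $n$ distinct lines in the plane, no three of them concurrent, and a disc whose
interior meets all the lines and contains all their intersection points.
We call this a {\it Baxter lattice}; cf. \cite{b}.
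At a vertex where the lines form the angles $\pi t$ and $\pi(1-t)$, the four
half-edges can be paired in three ways. Following \eqref{pos}, we give weight $t$ to the
pairing of half-edges forming the angle $\pi t$, weight $1-t$ to the other
non-crossing pairing, and weight $\ga t(1-t)$ to the crossing.

A choice of pairings at all vertices produces closed loops and $n$ open strands.
Its probability is proportional to the product of the vertex weights, with a factor
$\om$ for each closed loop. The strands define a random matching $\mu$ of the $2n$
boundary points, whose pairs we call {\it chords}. The coefficients of \eqref{prod}
describe $\mu$ for lines with distinct directions. Two perpendicular families of lines
give a rectangle of the square lattice.

Label the boundary points by $1,\dots,2n$ counterclockwise, and let $\theta_x$ be the
direction in which the line leaves the disc at $x$. The lines do not meet outside the
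disc, so we can take
$\theta_1\leqslant\dots\leqslant\theta_{2n}\leqslant\theta_1+2\pi$. Set
\[
w_{xy}=-w_{yx}=1-\frac{\theta_y-\theta_x}{\pi}\qquad\text{for}\quad x<y.
\]
These numbers do not depend on where the labelling starts. They lie in $[-1,1]$, and
$w_{xy}$ weakly decreases as $y$ goes counterclockwise around the circle from $x$.
A reflection of the lattice changes their signs.

A {\it crossing} of $\mu$ is a pair of chords $e_1e_3$ and $e_2e_4$ such that
$e_1,e_2,e_3,e_4$ are in counterclockwise order. For $a\in\mathbb Z/4\mathbb Z$ let
$\mu_a$ be obtained from $\mu$ by replacing these two chords with the single chord
$e_{a+2}e_{a+3}$. It leaves the points $e_a$ and $e_{a+1}$ unmatched.

\begin{thm}\label{thm:id}
Let $\Phi(x,y;\sigma)=-\Phi(y,x;\sigma)$ be any function of two boundary points and a
matching $\sigma$ of the remaining points. Then
\begin{equation}\label{id}
\ga\ \E\sum_{\text{\rm chords }xy}w_{xy}\,\Phi(x,y;\mu\setminus xy)
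=\E\sum_{\text{\rm crossings}}\ \sum_{a=1}^4\Phi(e_a,e_{a+1};\mu_a).
\end{equation}
\end{thm}

\begin{proof}
We write both sides as sums over the vertices. Orient a strand from $x$ to $y$ and
round its corners. If it is simple, its tangent rotates through the angle $-\pi w_{xy}$.
By Whitney's formula \cite{w}, each self-intersection adds $2\pi e$ to this angle. Here
$e=1$ if the direction of the second passage is obtained from that of the first by a
clockwise rotation through less than $\pi$, and $e=-1$ otherwise. Therefore
\begin{equation}\label{wh}
w_{xy}=\sum_{\text{turns}}\pm(1-t)+2\sum_{\text{self-intersections}}e.
\end{equation}
In the first sum $\pi t$ is the angle between the two half-edges of the turn. The
sign is plus if the outgoing half-edge follows the incoming one counterclockwise.
Substituting \eqref{wh} distributes the left hand side of \eqref{id} over the vertices.

Denote the inner sum on the right hand side by $S(e_1,e_2,e_3,e_4)$. It makes sense
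for any two chords $e_1e_3$ and $e_2e_4$. It is invariant under cyclic shifts and changes
sign when the order is reversed. To a vertex at which two distinct strands cross we
assign $S(e_1,e_2,e_3,e_4)$, where the $e_a$ are the boundary points reached along the
four half-edges taken counterclockwise. The algebraic intersection number of two
strands equals that of the straight segments with the same ends. Hence the assigned
values add up to the sum on the right hand side of \eqref{id}.

Now fix a vertex and the pairings at all other vertices. Number its half-edges
$1,2,3,4$ counterclockwise and let $b=\ga t(1-t)$ be its crossing weight. We compare the
contributions of this vertex, summed over its three pairings, and omit the common
weight of the rest of the configuration. After multiplication by $\ga$ and
by the vertex weight, a turn in \eqref{wh} gives $\pm b$.

Suppose that all four half-edges lead to boundary points $e_1,\dots,e_4$. The two
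non-crossing pairings give $b\,S(e_1,e_2,e_3,e_4)$ on the left, and the crossing gives the
same on the right.

In the remaining cases the right hand side gets no contribution, and $\mu$ is the same for
the three pairings. Suppose that $1$ and $2$ lead to the boundary while $3$ and $4$ are
joined to each other. Let the strand enter along $1$. The pairing $\{12,34\}$
has a closed loop and one positive turn. The pairing $\{14,23\}$ has two negative turns.
The crossing has a self-intersection with $e=1$. The total coefficient of $\Phi$ is
\[
(\om-2+2\ga)\,b=0.
\]
If $1$ and $3$ lead to the boundary while $2$ and $4$ are joined, then each non-crossing
pairing has two turns of opposite signs, and the crossing gives no self-intersection.
If no half-edge leads to the boundary, there is no contribution at all.
\end{proof}

\begin{example}\label{ex:three}
Divide the boundary into three arcs $P,Q,R$ in counterclockwise order. Let $f_{PQ}(x,y)$
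equal $1$ on $P\times Q$, equal $-1$ on $Q\times P$, and vanish elsewhere. For a crossing,
the sum $\sum_a f_{PQ}(e_a,e_{a+1})$ is $1$ if its ends meet all three arcs, and is $0$
otherwise. So the mean number of crossings meeting all three arcs is
$\ga\,\E\sum w_{xy}$, where the sum is over the chords with $x\in P$ and $y\in Q$.
\end{example}

\section{Upper bound}

A {\it segment} is a set $I$ of consecutive boundary points with the same direction.
Let $O$ be the set of points outside $I$ which are joined to points of $I$.
For $y\notin I$ the number $w_{xy}$ is the same for all $x\in I$, and we denote it by $w_y$.
Put
\[
d(I)=|O|,\qquad d^{\,\circ}(I)=\sum_{y\in O}|w_y|,\qquad W(I)=\sum_{y\in O}w_y.
\]
In a rectangle, $|w_y|$ equals $1$, $1/2$ or $0$ when $y$ lies on the same side as $I$,
on an adjacent side or on the opposite side, respectively. Thus $d^{\,\circ}(I)$ controls
all chords leaving $I$ except those going to the opposite side. The exception is
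necessary, since the rectangle may be very thin.

Let $F$ be a function on subsets of the complement of $I$. Apply Theorem~\ref{thm:id} to
$\Phi=(\mathbf 1_I(x)-\mathbf 1_I(y))\,F(O(\sigma))$. For a crossing with one or three ends
in $I$ the two nonzero terms cancel. We are left with
\begin{equation}\label{two}
\ga\ \E\sum_{y\in O}w_y\,F(O\setminus y)=\E\sum\big(F(O\setminus k)-F(O\setminus l)\big).
\end{equation}
The last sum is over the crossings with ends $i,j,k,l$ in counterclockwise order such that
$i,j\in I$ and $k,l\notin I$. In each of its terms $w_k\geqslant w_l$.

\begin{lem}\label{lem:exp}
For every segment $I$ and $t\geqslant0$ we have
\[
\E\exp\big({\pm}\, t\,W(I)-(e^t-1-t)\,d(I)\big)\leqslant1.
\]
\end{lem}

\begin{proof}
Fix $m\geqslant 1$. Let $F(O')=\exp\big(t\sum_{y\in O'}w_y\big)$ if $|O'|=m-1$, and let
$F(O')=0$ otherwise. The right hand side of \eqref{two} is then nonpositive. Since
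$w-we^{-tw}\leqslant e^t-1$ for $|w|\leqslant1$, the function
$\psi(t)=\E\big[e^{tW(I)}\mathbf 1_{d(I)=m}\big]$ satisfies $\psi'\leqslant m(e^t-1)\psi$.
This also holds for $m=0$. Integrating and summing over $m$ gives the claim with the plus
sign. The other sign follows by reflection.
\end{proof}

\begin{thm}\label{thm:up}
There is an absolute constant $C$ such that for any segment $I$ of $\ell$ points
in any Baxter lattice and any $t\geqslant0$,
\[
\PP\big(d^{\,\circ}(I)\geqslant t^2\big)\leqslant C\,\ell^{\,C}e^{-t/2}.
\]
In particular, $\E d^{\,\circ}(I)=O((\log\ell)^2)$ for $\ell\geqslant2$.
\end{thm}

\begin{proof}
Write $w^{\pm}=\max(\pm w,0)$ and $W^{\pm}=\sum_{y\in O}w_y^{\pm}$. Set
\[
p=\sqrt{1+W^-},\qquad q=\sqrt{1+W^+},\qquad m=m(I)=\max(p,q),\qquad
\mathcal U(I)=\E\big[m\,e^m\big].
\]
Since $m\,e^m\geqslant\exp\big(\tfrac12\sqrt{d^{\,\circ}(I)}\big)$, it suffices to show that
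$\mathcal U(I)\leqslant C\ell^{\,C}$. For a single point $m\leqslant\sqrt2$, so this follows
by repeated halving from the next lemma.

\begin{lem}
If $I$ is cut into two segments $I_1$ and $I_2$, then
$\mathcal U(I)\leqslant36\,e^{17}\big(\mathcal U(I_1)+\mathcal U(I_2)\big)$.
\end{lem}

\begin{proof}
Let $I_1$ precede $I_2$. Let $\alpha$ be the sum of $w_y^-$ over the points $y\in O$
joined to $I_2$, and let $\beta$ be the sum of $w_y^+$ over those joined to $I_1$. Then
\begin{equation}\label{split}
W^-(I_1)=W^--\alpha,\qquad W^+(I_2)=W^+-\beta.
\end{equation}
Use \eqref{two} with $F=g(W^+)$, where $g(s)=\exp\sqrt{1+s}$. For $s\geqslant0$ with
$W^+-1\leqslant s\leqslant W^+$ we have $e^q/(4q)\leqslant g'(s)\leqslant e^q/q$. Hence
\[
\sum_{y\in O}w_y\,g(W^+-w_y^+)\geqslant(q^2-p^2)\,e^q-q\,e^q.
\]
All terms on the right hand side of \eqref{two} are nonpositive. A chord from $I_1$ to a
point $k\in O$ with $w_k>0$ crosses every chord from $I_2$ to a point $l\in O$ with $w_l<0$.
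Such a pair gives a term which is at most $-w_k^+w_l^-\,e^q/(4q)$. As $\ga\leqslant1$, we obtain
\[
\E\Big[(q^2-p^2)\,e^q+\frac{\alpha\beta}{4q}\,e^q\Big]\leqslant\E\big[q\,e^q\big].
\]
By reflection, the same inequality holds with $p$ and $q$ interchanged. Put $\delta=|p-q|$
and note that
\[
(q^2-p^2)(e^q-e^p)\geqslant\delta\,(1-e^{-\delta})\,m\,e^m\geqslant(\delta-1)\,m\,e^m.
\]
Adding the two inequalities therefore gives
\[
\E\Big[\Big(\delta+\frac{\alpha\beta}{4m^2}\Big)\,m\,e^m\Big]\leqslant3\,\mathcal U(I).
\]
So at least half of $\mathcal U(I)$ comes from the event $\delta+\alpha\beta/(4m^2)\leqslant6$.
On this event $\min(p,q)^2\geqslant m^2-12m$ and $\min(\alpha,\beta)\leqslant5m$.
By \eqref{split}, the number $m'=\max(m(I_1),m(I_2))$ satisfies $m'^{\,2}\geqslant m^2-17m$,
and thus $m'\geqslant m-17$. Since $m'\geqslant1$, this yields
$m\,e^m\leqslant18\,e^{17}m'e^{m'}$, and the lemma follows.
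\end{proof}

This completes the proof of the theorem.
\end{proof}

\section{Lower bound}

From now on $c$ and $C$ denote positive constants which depend only on $\om$ and may change
from line to line.

\begin{thm}\label{thm:low}
There are $c>0$ and $\ell_0$, depending only on $\om$, such that for any segment $I$
of $\ell\geqslant\ell_0$ points in any Baxter lattice,
\[
\E\exp\Big({-}\frac{d(I)}{\log\ell}\Big)\leqslant\ell^{-c}.
\]
In particular, $d(I)\geqslant\frac c2(\log\ell)^2$ with probability at least $1-\ell^{-c/2}$.
\end{thm}

We first prove an estimate at a single scale. Let $r$ be odd, and let $B_1,\dots,B_8$ be
consecutive {\it blocks} of $r$ points in $I$. Let $B_0$ and $B_9$ be the parts of $I$
before and after them, possibly empty, and let $B_{10}$ be the complement of $I$.
These eleven arcs will be called {\it cells}.

A chord is {\it active} if it joins two different cells, at least one of which is a block.
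The chords joining $B_a$ and $B_{a+1}$ with $0\leqslant a\leqslant8$ are {\it short}, and
$N_a$ denotes their number. The other active chords are {\it long}, and $Z$ denotes their
number. Set
\[
N=Z+N_0+\dots+N_8,\qquad \nu=\sqrt{N+A},
\]
where the constant $A\geqslant4$ will be chosen below. We have $N\geqslant1$ because $r$ is odd.
For $0\leqslant\tau\leqslant1$ we write
\[
\av{G}=\E\big[G\,e^{-\tau d(I)}\big]\big/\,\E\big[e^{-\tau d(I)}\big].
\]

\begin{prop}\label{prop:scale}
There are $A$ and $\tau_0,c>0$, depending only on $\om$, such that
$\av{Z/\nu}\geqslant c$ whenever $\tau\leqslant\tau_0$ and $\tau\av{\nu}\leqslant1$.
\end{prop}

\begin{proof}
Call an antisymmetric function $f(x,y)$ {\it admissible} if $|f|\leqslant1$, it depends only
on the cells of $x$ and $y$, and it vanishes unless one of these cells is a block.
Let $Y$ be either the constant $1$ or the number of chords joining two disjoint unions
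of cells. Put
\[
\mathsf w(f,Y)=\sum_{\text{chords }xy}w_{xy}f(x,y)\,Y(\mu\setminus xy),\qquad
\mathsf x(f,Y)=\sum_{\text{crossings}}\sum_{a=1}^4f(e_a,e_{a+1})\,Y(\mu_a).
\]
We omit $Y$ from the notation when $Y=1$. Let $G$ be a function of the numbers of chords
joining pairs of different cells, and define
\[
\nabla G=\max_\sigma\big|G(\sigma)\,e^{-\tau(d_\sigma(I)-d_\mu(I))}-G(\mu)\big|.
\]
Here $\sigma$ runs over the matchings $\mu\setminus xy$ and $\mu_a$ occurring in \eqref{id},
and a subscript indicates the matching in which $d(I)$ is counted. Each of
$N,Z,N_a,Y$ and $d(I)$ changes by at most $2$ between $\mu$ and $\sigma$. Finally, let $X$ be the
number of crossings whose ends meet at least three cells, including a block.

\begin{lem}\label{lem:err}
For admissible $f$ we have
\[
\big|\av{\big(\ga\,\mathsf w(f,Y)-\mathsf x(f,Y)\big)\,G}\big|
\leqslant4\,\av{(N+X)(Y+2)\,\nabla G}.
\]
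\end{lem}

\begin{proof}
Apply \eqref{id} to $\Phi=f(x,y)\,Y(\sigma)\,G(\sigma)\,e^{-\tau d_\sigma(I)}$. For a crossing
with no end in a block, or with all ends in one cell, all four terms vanish. If the ends meet
exactly two cells, then only two terms can be nonzero. They have opposite values of $f$, and
their matchings $\mu_a$ have the same numbers of chords between different cells, so they cancel.
The same applies to $\mathsf x(f,Y)$. At most $N+4X$ terms remain, and in each of them we replace
$G(\sigma)\,e^{-\tau d_\sigma(I)}$ by its value at $\mu$.
\end{proof}

Write $\zeta=\av{Z/\nu}$. We may assume that $\zeta\leqslant1$.

\medskip\noindent
{\it Step 1: bounds for the error terms.}
Let $G=\nu^{-s}$ with $s=1,2,3$, so that $\nabla G\leqslant C(A^{-1}+\tau)\,G$.
Apply Lemma~\ref{lem:err} to the functions $f_{PQ}$ of Example~\ref{ex:three}, where $P$ is a
block and $Q$ is a union of consecutive cells immediately following it. We have
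$\mathsf w(f_{PQ})\leqslant N$, and the sum of $\mathsf x(f_{PQ})$ over all these choices is
at least $X$. Therefore
\[
\av{XG}\leqslant C\av{NG}+C(A^{-1}+\tau)\av{(N+X)\,G},
\]
with $C$ independent of $A$. For large $A$ and small $\tau_0$ this gives
\begin{equation}\label{XN}
\av{X\nu^{-s}}\leqslant C\av{N\nu^{-s}},\qquad s=1,2,3.
\end{equation}

Next, for $p=0,1,2$ take
\begin{equation}\label{PQR}
P=B_{p+1}\cup B_{p+2}\cup B_{p+3},\qquad Q=B_{p+4}\cup B_{p+5}\cup B_{p+6},
\end{equation}
and let $R$ be the rest of the boundary. Let $X_p$ count the crossings meeting all three arcs.
The function $f=f_{PQ}+f_{QR}+f_{RP}$ is admissible and satisfies
\[
\mathsf x(f)=3X_p,\qquad \mathsf w(f)\geqslant N_p+N_{p+3}+N_{p+6}-Z.
\]
Summing over $p$, we find that for any $G\geqslant0$,
\begin{equation}\label{NG}
\ga\av{NG}\leqslant\av{\big(4Z+3(X_0+X_1+X_2)\big)\,G}+C\av{(N+X)\,\nabla G}.
\end{equation}

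For $a\in\{p,p+3,p+6\}$ put $V=B_a\cup B_{a+1}$, and let $U$ be the one of $P,Q,R$ which contains
neither of these two cells. Let $T_a$ be the number of crossings formed by a chord counted by $N_a$ and a
chord from $V$ to $U$. Chords from $V$ to $U$ are long. In a crossing counted by $X_p$ each chord joins
two different arcs among $P,Q,R$, so both are active. If one of them is short, then the crossing is
counted by one of the $T_a$. Hence
\begin{equation}\label{Xp}
X_p\leqslant NZ\qquad\text{and}\qquad X_p\leqslant T_p+T_{p+3}+T_{p+6}+Z^2.
\end{equation}

Take $G=\nu^{-3}$ in \eqref{NG}. By \eqref{XN} and \eqref{Xp},
\[
\ga\av{N\nu^{-3}}\leqslant13\,\zeta+C(A^{-1}+\tau)\av{N\nu^{-3}}.
\]
We now fix $A$ and $\tau_0$ so that the last coefficient is at most $\ga/2$. Together with
\eqref{XN} and the inequalities $N\leqslant\nu^2\leqslant(A+1)N$, this yields
\begin{equation}\label{mom}
\av{(N+X)(\nu^{-2}+\tau\nu^{-1})}\leqslant C,\qquad
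\av{(N+X)\,\nu^{-3}}+\av{\nu^{-1}}\leqslant C\zeta.
\end{equation}

\medskip\noindent
{\it Step 2: the numbers $T_a$.}
Let $a=p$ or $a=p+3$. Put $J=B_{a+1}\cup B_{a+2}$ and $f(x,y)=\mathbf 1_J(y)-\mathbf 1_J(x)$.
Then $\mathsf x(f)=0$, and $\mathsf w(f)$ differs from $D=N_a-N_{a+2}$ by at most $Z$.
Take $G=h(D/\nu)/\nu$, where $h(t)=\max(-1,\min(1,t))$. Since $|D|\leqslant\nu^2$, the ratio
$D/\nu$ changes by at most $C/\nu$ between $\mu$ and $\sigma$. Thus
$\nabla G\leqslant C(\nu^{-2}+\tau\nu^{-1})$, and Lemma~\ref{lem:err} with \eqref{mom} gives
$\av{\mathsf w(f)\,G}\leqslant C$. As $\mathsf w(f)\,G\geqslant(|\mathsf w(f)|-\nu-2Z)/\nu$, we get
\begin{equation}\label{flat}
\av{|\mathsf w(f)|/\nu}\leqslant C.
\end{equation}

Let $Y\leqslant Z$ be the number of chords between $U$ and $V$. We claim that
\begin{equation}\label{TY}
\mathsf w(f,Y)\leqslant\big(|\mathsf w(f)|+1\big)\,Z,\qquad
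\mathsf x(f,Y)\geqslant T_a-Z^2.
\end{equation}
The first inequality holds because $Y(\mu\setminus xy)$ equals $Y$, except for $Y$ chords where
it equals $Y-1$.

For the second, note that the four values of $f$ at a crossing add up to zero. So in each term
we may replace $Y$ by the indicator that the new chord joins $U$ and $V$. Consider a crossing
counted by $T_a$. Its ends are $x\in B_a$, $v\in V$, $y\in B_{a+1}$ and $u\in U$ in
counterclockwise order. It has a term equal to $1$, coming from the pair $(x,v)$ if
$v\in B_{a+1}$ and from $(v,y)$ if $v\in B_a$.

Any crossing has at most one negative term. After a cyclic shift, such a term has $e_1\in J$
and $e_2\notin J$, while $e_3e_4$ joins $U$ and $V$. Going counterclockwise from the end of $J$
we meet $B_{a+3}$, then $U$, and only later $V$. So $e_3\in U$, $e_4\in V$ and
$e_2\in B_{a+3}\cup U$. Both chords $e_1e_3$ and $e_2e_4$ are then long. This proves \eqref{TY}.

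\medskip\noindent
{\it Step 3: restriction to small $Z/\nu$.}
For $0<\ve<1$ choose a smooth function $\chi:[0,\infty)\to[0,1]$ which equals $1$ near $0$,
vanishes on $[\ve,\infty)$ and satisfies $t\,|\chi'(t)|\leqslant\ve$. A slowly varying function
of $\log t$ has these properties. Put $G=\chi(t)/\nu^2$ with $t=Z/\nu$. Constants $C_\ve$ below may
also depend on $\ve$.

Since $t$ changes by at most $C/\nu$ between $\mu$ and $\sigma$, we have $\nabla G=0$ unless
$Z\leqslant\ve\nu+C$. By Taylor's formula,
\[
\nabla G\leqslant C\,|\chi'(t)|\,\nu^{-3}+C_\ve\,\nu^{-4}+C\tau\nu^{-2}.
\]
Using $\tau\nu^{-2}\leqslant\ve\tau\nu^{-1}+\ve^{-1}\nu^{-3}$ we deduce that
\[
(Z+3)\,\nabla G\leqslant C\ve\,(\nu^{-2}+\tau\nu^{-1})+C_\ve\,\nu^{-3}.
\]
By \eqref{mom}, the right hand side in Lemma~\ref{lem:err} is therefore at most
$C\ve+C_\ve\zeta$, both for $Y=1$ and for $Y\leqslant Z$.

We have $Z\leqslant\ve\nu$ whenever $G\ne0$. Hence \eqref{flat} and \eqref{TY} give
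\[
\av{T_aG}\leqslant\av{\big(Z^2+Z+Z\,|\mathsf w(f)|\big)\,G}+C\ve+C_\ve\zeta
\leqslant C\ve+C_\ve\zeta.
\]
The case $a=p+6$ is the mirror image of the case $a=p$, so this bound holds for all $a$.
By \eqref{NG} and \eqref{Xp} we conclude that $\av{NG}\leqslant C\ve+C_\ve\zeta$.
On the other hand, $NG\geqslant1-C_\ve Z/\nu-A/\nu$, so that $\av{NG}\geqslant1-C_\ve\zeta$ by
\eqref{mom}. Thus $1\leqslant C\ve+C_\ve\zeta$. Choosing $\ve$ small gives $\zeta\geqslant c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
Identify $I$ with $\{1,\dots,\ell\}$ and take $\tau=1/\log\ell$, with $\ell$ so large that
$\tau\leqslant\tau_0$. Let $\Delta$ be the maximum of $\av{d(J)}$ over all segments $J\subset I$.
We first show that
\begin{equation}\label{Del}
\Delta\geqslant c\,(\log\ell)^2.
\end{equation}
For any choice of blocks we have $\av{\nu}^2\leqslant A+8\Delta$. If this bound exceeds
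$(\log\ell)^2$, then \eqref{Del} holds for large $\ell$. Otherwise Proposition~\ref{prop:scale}
applies to every choice of blocks.

For $0\leqslant z\leqslant\ell$ let $K^+(z,r)$ be the number of points of $I\cap(z,z+r]$ whose
partner is not in $(z,\ell]$. Let $K^-(z,r)$ be the number of points of $I\cap(z-r,z]$ whose partner
is not in $[1,z]$. Both are nondecreasing in $r$. Write $B_a=(z_{a-1},z_a]$ for the blocks.

Consider a long chord with an end in a block $B_b$. If its other end is an earlier point of $I$,
then it is counted by $K^+(z_{b-2},2r)-K^+(z_{b-2},r)$. If that end is a later point of $I$, then it is
counted by $K^-(z_{b+1},2r)-K^-(z_{b+1},r)$. If the chord leaves $I$, it is counted by the first
difference when $b\geqslant2$ and by the second when $b=1$. All values of $K^\pm$ used here count
active chords, so they do not exceed $\nu^2$. Therefore
\[
\frac Z\nu\leqslant2\sum_{a=0}^8\sum_{\pm}\Big(\sqrt{K^\pm(z_a,2r)}-\sqrt{K^\pm(z_a,r)}\Big).
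\]
Take averages and sum over all $r=3^j\leqslant\ell/16$ and over all positions of the blocks.
There are at least $\ell/2$ positions for each $r$. The intervals $[r,2r]$ are disjoint, so
\[
c\,\ell\log\ell\leqslant18\sum_{z=0}^{\ell}\sum_\pm\av{\sqrt{K^\pm(z,\ell)}\,}
\leqslant36\,(\ell+1)\sqrt\Delta.
\]
This proves \eqref{Del}.

Now put $\Gamma=-\log\E e^{-\tau d(I)}$. Since $\av{e^{\tau d(I)}}=e^\Gamma$, Jensen's inequality
gives $\av{d(I)}\leqslant\Gamma/\tau$. For an initial segment $J$ of $I$, the chords from $J$ to
$I\setminus J$ have $w=1$, and so $W(J)\geqslant d(J)-2d(I)$. By Lemma~\ref{lem:exp} with $t=1$
and the inequality $e-2<3/4$,
\[
\av{e^{\,d(J)/4-2d(I)}}\leqslant e^\Gamma\ \E e^{\,W(J)-3d(J)/4}\leqslant e^\Gamma.
\]
Hence $\av{d(J)}\leqslant8\av{d(I)}+4\Gamma\leqslant12\,\Gamma/\tau$. Any segment in $I$ is a
difference $J'\setminus J$ of initial segments, and $d(J'\setminus J)\leqslant d(J')+d(J)$.
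So $\Delta\leqslant24\,\Gamma/\tau$, and \eqref{Del} gives $\Gamma\geqslant c\log\ell$.
\end{proof}

\section{The square and the half-plane}

Consider a rectangle of the square lattice with sides $S_1,\dots,S_4$ in counterclockwise order.
Let $N_{ab}$ be the number of chords joining $S_a$ and $S_b$. The numbers $N_{13}$ and $N_{24}$ are
the {\it spanning numbers}. Every chord counted by the first crosses every chord counted by the
second. Hence Example~\ref{ex:three} with $P=S_1$ and $Q=S_2$ gives
\begin{equation}\label{span}
\E\big[N_{13}N_{24}\big]\leqslant\frac\ga2\ \E N_{12}.
\end{equation}

We will also use Proposition~\ref{prop:scale} with $\tau=0$. We have $\nu^2\geqslant d(B_1)$, so
Theorem~\ref{thm:low} shows that $\nu\geqslant c\log r$ outside an event of probability at most
$r^{-c}$. On that event $Z/\nu\leqslant\nu<c\log r$, so its contribution to $\E[Z/\nu]$ tends to
zero. It follows that for all large odd $r$,
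\begin{equation}\label{EZ}
\E Z\geqslant c\log r.
\end{equation}

\begin{cor}\label{cor:sq}
The following hold in the $L\times L$ square for large $L$.
\begin{enumerate}
\item[\rm(i)] With probability tending to $1$ we have
$c\,(\log L)^2\leqslant N_{12}\leqslant C\,(\log L)^2$.
\item[\rm(ii)] We have $\E\big[N_{13}N_{24}\big]\leqslant C\,(\log L)^2$. In particular,
$\min(N_{13},N_{24})\leqslant t\log L$ with probability at least $1-C/t^2$.
\item[\rm(iii)] The mean number of chords whose ends are at distance at least $L/11$ along the
boundary is at least $c\log L$.
\end{enumerate}
\end{cor}

\begin{proof}
We have $N_{12}\leqslant2\,d^{\,\circ}(S_1)$. So Theorem~\ref{thm:up} gives the upper bound in (i)
and, together with \eqref{span}, gives (ii).

By Theorem~\ref{thm:low}, with probability tending to $1$ both $d(S_1)$ and $d(S_2)$ are at least
$c\,(\log L)^2$. Lemma~\ref{lem:exp} with $t=1/8$ shows that
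\[
\PP\big(|W(S_a)|\geqslant d(S_a)/8,\ \ d(S_a)\geqslant m\big)\leqslant2\,e^{-m/200}.
\]
So we may also assume that $|W(S_a)|\leqslant d(S_a)/8$ for $a=1,2$. By (ii) we may assume that one
of the spanning numbers is at most $(\log L)^{3/2}$. If it is $N_{13}$, then
\[
N_{12}=\tfrac12\big(d(S_1)-N_{13}\big)+W(S_1)\geqslant d(S_1)/4.
\]
If it is $N_{24}$, the same argument applies to $S_2$. This proves (i). For (iii), apply
\eqref{EZ} with an odd $r$ between $L/11$ and $L/10$, placing the blocks in the middle of $I=S_1$.
\end{proof}

Now let the bottom side $S_1$ have $M$ points and let $S_2$ have $H$ points. Put the origin at a
uniformly chosen point of $S_1$. The chords with both ends in $S_1$ form a random partial matching
of $\mathbb Z$. A {\it half-plane state} is a subsequential local limit of its law as $H\to\infty$
and then $M\to\infty$. Such limits exist by compactness and are translation invariant. For an interval
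$I$, the number $d(I)$ counts the points of $I$ which have no partner in $I$, so it is a local function.

\begin{cor}\label{cor:half}
In any half-plane state all points are matched almost surely. For an interval $I$ of
$\ell\geqslant2$ points, the inequalities \eqref{main} hold with probability at least
$1-C\ell^{-c}$. The length $\lambda$ of the chord at the origin satisfies
\[
\PP(\lambda>r)\geqslant c\,\frac{\log r}{r}\qquad\text{and}\qquad
\sum_{r<\ell}\PP(\lambda>r)\leqslant C\,(\log\ell)^2
\]
for all large $r$ and $\ell$.
\end{cor}

\begin{proof}
Fix $M$ and let $H\to\infty$. By Theorem~\ref{thm:low}, the number $N_{24}\geqslant d(S_2)-2M$ tends
to infinity in probability. The right hand side of \eqref{span} is at most $M$, so $N_{13}=0$ with
probability tending to $1$. On this event $d(I)\leqslant2\,d^{\,\circ}(I)$ for every segment
$I\subset S_1$. Theorems~\ref{thm:up} and \ref{thm:low} thus pass to the limit. They give \eqref{main}
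together with $\E d(I)\leqslant C(\log\ell)^2$.

The density of unmatched points is at most $\E d(I)/\ell$ for every $\ell$, so it is zero.
Translation invariance now gives $\E d(I)=\E\min(\lambda,\ell)$, which proves the last inequality.
Finally, a long chord has an end among the $8r$ points of the blocks with no partner in $S_1$ within
distance $r$. So \eqref{EZ} gives $8r\,\PP(\lambda>r)\geqslant c\log r$ for large odd $r$, and the case of
even $r$ follows by monotonicity.
\end{proof}

\begin{remark}\label{rem:open}
Heuristically, two boundary points at distance $r$ are joined with probability $K(r)/(\pi r^2)$.
With \eqref{pred} this suggests that $d(I)/(\log\ell)^2$ converges to $(2-\om)/(2\pi^2)$.
Our estimates do not give this limit. They also do not determine the mean of a single spanning
number, and they concern the boundary strands only, not the closed loops in the bulk.
\end{remark}

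\end{document}
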